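# Pistons with Friction: Constant Recourse on Unrelated Machines and a Counterexample to the Shortest Augmenting Path Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use an auction, which resembles the hydraulic system of Gonczarowski and Tennenholtz with static friction added, to study online assignment with reassignments. For makespan minimization on unrelated machines, we obtain a deterministic $(2+\varepsilon)$-competitive algorithm with constant amortized recourse. No algorithm was known in which both quantities are constant, and the constant $2$ cannot be lowered. We then consider the same mechanism without spare capacity, namely the shortest augmenting path rule for online bipartite matching. We show that it can make $\Omega(n(\log n/\log\log n)^2)$ reassignments. This disproves the $O(n\log n)$ conjecture of Chaudhuri, Daskalakis, Kleinberg and Lin.

## 1. Previous work and new results

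### 1.1 Unrelated machines

Jobs arrive one at a time. Job $j$ reveals a moving cost $w_j>0$ and a size $p_{ij}\in(0,\infty]$ on each machine $i$. At least one of these sizes is finite. After each arrival, the algorithm outputs an assignment of all jobs so far. It pays $w_j$ whenever the machine of $j$ differs between consecutive outputs.

The algorithm has *amortized recourse* $\beta$ if its total payment is always at most $\beta\sum_j w_j$, summed over the jobs so far. The standard case is $w_j=1$. Let $\mathrm{OPT}$ be the current optimal makespan, and let $p_{\max}$ be the largest finite size seen so far.

Without reassignments, the optimal competitive ratio on $m$ machines is $\Theta(\log m)$ [1, 2]. With reassignments and $n$ jobs, the best previous bounds are as follows.

| Source | Setting | Ratio | Amortized recourse |
|---|---|---|---|
| Gupta, Kumar, Stein [11]; general costs by Berndt, Eberle, Megow [4] | restricted assignment | $O(\log\log mn)$ | $O(1)$ |
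| Krishnaswamy, Li, Suriyanarayana [12] | unrelated, randomized | $O(\log\log n/\log\log\log n)$ | $O(1)$ |
| Krishnaswamy, Li, Suriyanarayana [12] | unrelated, deterministic | $2+\varepsilon$ | $O(\varepsilon^{-5}\log(1/\varepsilon)\log n)$ |

These results leave open whether the ratio and the recourse can both be constant, even for restricted assignment.

**Theorem 1.** *For every $\varepsilon\in(0,1]$, there is a deterministic online algorithm for unrelated machines whose makespan is always at most*
$$(1+\varepsilon)\,\mathrm{OPT}+\min\{\mathrm{OPT},p_{\max}\}\le(2+\varepsilon)\,\mathrm{OPT}.$$
*Its amortized recourse is $O(\varepsilon^{-2}\log(2/\varepsilon))$ for arbitrary moving costs. It needs no knowledge of $\mathrm{OPT}$ or $n$. For unit costs, its running time is polynomial in the input length and $1/\varepsilon$.*

The constant $2$ is optimal, regardless of running time. If all sizes lie in $\{1,\infty\}$ and $\mathrm{OPT}=1$, an algorithm with ratio below $2$ must maintain a matching. Grove, Kao, Krishnan and Vitter [10] showed that this requires $\Omega(n\log n)$ reassignments in the worst case. Thus the infimum of the ratios achievable deterministically with constant recourse is exactly $2$.

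### 1.2 Shortest augmenting paths

In online bipartite matching with reassignments, the servers are given and the clients arrive with their edges. The *shortest augmenting path* algorithm (SAP) matches each new client along a shortest augmenting path.

Chaudhuri, Daskalakis, Kleinberg and Lin [8] conjectured in 2009 that SAP makes $O(n\log n)$ reassignments on $n$ clients. This is known for random arrival order [8] and for forests [7]. For general graphs, Bernstein, Holm and Rotenberg [5] proved $O(n\log^2 n)$. The best lower bound has remained the $\Omega(n\log n)$ of [10].

Recently, Baligács, Bosek, Putra, Sokołowski and Zych-Pawlewicz [3] proved an $\Omega(n\log^2 n)$ bound in the *malicious* model, where an adversary replaces the matching after every arrival. Their result leaves the original conjecture open. We disprove it.

**Theorem 2.** *There is a constant $c>0$ such that, for infinitely many $n$, there is a distribution over instances with the following properties. Each instance has $n$ clients, $n$ servers and a perfect matching. For every online tie-breaking rule, deterministic or randomized, SAP makes at least*
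$$c\,n\left(\frac{\log n}{\log\log n}\right)^2$$
*reassignments with probability $1-o(1)$.*

So the upper bound of [5] is tight for SAP up to a factor $O((\log\log n)^2)$. A distribution is needed in order to cover all tie-breaking rules: on any one such instance, a rule that follows a fixed final perfect matching never reassigns.

### 1.3 A hydraulic analogy

Gonczarowski and Tennenholtz [9] represent resources by containers and demand by liquid. Pistons press the liquid into other permitted containers, and a piston that cannot reach its target height certifies infeasibility. In their model with I.D.-dependent weighting, liquid changes volume as it moves between containers. This is how a job behaves on unrelated machines.

Our algorithm is an auction that can be described in similar terms: prices are pressures, and jobs are indivisible drops with *static friction*. A drop leaves its container only when its volume, multiplied by the rise in pressure since it arrived, reaches its moving cost. The pressures then pay for all movement, and a little spare capacity bounds their sum. No fractional solution has to be rounded, so we avoid the step that causes the non-constant losses in [11, 12].

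The pressure increments are related to the bidding increments in Bertsekas's auction algorithm [6]. The use of monotone labels as a dual solution against smaller capacities comes from [11, 12]. Discarding sizes above the target makespan is due to Lenstra, Shmoys and Tardos [13].

SAP is a friction rule with no spare capacity. The pressure at a server is its distance to a free server, and a client slides only across a pressure drop of one. Our counterexample can be pictured as a piston that advances through a stack of rows, pushing a wave of displaced liquid ahead of it. The wave crosses every row $k$ times, and this is repeated at $k$ scales. This picture illustrates the construction, whose proof is purely combinatorial.

## 2. Proof of Theorem 1

### 2.1 A fixed piston height

Fix $T>0$ and $\delta\in(0,1]$. Machine $i$ is *eligible* for job $j$ if $p_{ij}\le T$.

The procedure $\mathrm{Press}(T)$ keeps a load $L_i$ and a *pressure* $h_i$ for each machine, all initially zero. Each placed job $j$ has a *yield point* $\theta_j$. Let $W$ be the total moving cost of the jobs given to the procedure so far, including the one being inserted.

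If a new job has no eligible machine, the procedure **fails**. Otherwise the job is declared *loose*. While there is a loose job $j$, do the following.

1. **Place.** Put $j$ on an eligible machine $i$ minimizing $p_{ij}h_i$, so that $j$ is no longer loose. Set
$$\theta_j=h_i+w_j/p_{ij}.$$
2. **Press.** Let $j'$ be a job on $i$ with the smallest yield point.
   - If $L_i-p_{ij'}<(1+\delta)T$, end this step.
   - Otherwise raise $h_i$ to $\theta_{j'}$. If now $\delta T\sum_{i'}h_{i'}>W$, **fail**. If not, evict $j'$ from $i$, declare it loose, and repeat this step.

**Lemma 3.**

*(a) If the jobs given to $\mathrm{Press}(T)$ have a schedule of makespan at most $T$, the procedure does not fail.*

*(b) After every successful insertion, each load is at most $(1+\delta)T+\min\{T,p_{\max}\}$.*

*(c) The total moving cost of all evictions so far is at most $4W/\delta$. In particular, every insertion terminates.*

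*Proof.* Three invariants hold throughout.

- **(I1)** Pressures never decrease, and $h_i\le\theta_j$ for every job $j$ on $i$. The inequality holds at placement, and $h_i$ changes only by being set to the smallest yield point on $i$.
- **(I2)** If $h_i>0$, then $L_i\ge(1+\delta)T$. The load is at least this large whenever the pressure is raised, and no eviction takes it below this value.
- **(I3)** If $j$ is on $i$ and $i'$ is eligible for $j$, then $p_{ij}\theta_j\le w_j+p_{i'j}h_{i'}$. This holds at placement by the choice of $i$. Afterwards, the right side can only increase.

(a) Let $\sigma$ be a schedule of makespan at most $T$. Then $\sigma(j)$ is eligible for every job $j$. Applying (I2), (I1) and (I3) in turn gives
$$
(1+\delta)T\sum_i h_i\le\sum_i h_iL_i\le\sum_i\sum_{j\text{ on }i}p_{ij}\theta_j
\le W+\sum_j p_{\sigma(j)j}\,h_{\sigma(j)}\le W+T\sum_i h_i .
$$
Including the loose jobs in the third inequality only increases its right side. Hence $\delta T\sum_i h_i\le W$ at all times, and neither kind of failure occurs.

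(b) When step 2 ends, $L_i<(1+\delta)T+p_{ij'}$, where $p_{ij'}\le\min\{T,p_{\max}\}$. This load does not change until the next placement on $i$.

(c) The argument for (b) shows that a load is at most $(2+\delta)T$ before any placement. So it is at most $(3+\delta)T\le4T$ at all times.

Whenever $h_i$ rises by $\Delta$, credit each job $j$ on $i$ with $p_{ij}\Delta$. The total credit issued is at most $4T\sum_i h_i$. Between a placement of $j$ on $i$ and the ensuing eviction, $h_i$ rises by exactly $w_j/p_{ij}$. Thus $j$ collects credit $w_j$ during that stay, which pays for the eviction.

At every eviction, the failure test guarantees $T\sum_i h_i\le W/\delta$. This proves the bound. Each eviction costs at least $\min_j w_j>0$, so there are finitely many. ∎

### 2.2 An unknown optimum

We use geometric guessing. Let $T_0$ be the smallest size of the first job, and put
$$\delta=\frac{\varepsilon}{10},\qquad T_r=(1+\delta)^rT_0,\qquad K=1+\left\lceil\frac{2\log(1/\delta)}{\log(1+\delta)}\right\rceil .$$

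The algorithm runs in stages $r=0,1,2,\dots$. A job is *born* in the stage in which it first appears in an output. Its *home* is its machine in the last output of that stage. In stage $r$, jobs born in stages up to $r-K$ are *retired* and sit at their homes. All other jobs are *active*.

Stage $r$ starts a fresh copy of $\mathrm{Press}(T_r)$, which ignores the retired jobs. It first inserts all active jobs, including the newly arrived job that awaits an output. It then inserts later arrivals as they come. These computations are internal, and an output is produced only when all jobs that have arrived are placed. On any failure, the algorithm moves to stage $r+1$.

By Lemma 3(a), a failure in stage $r$ implies $\mathrm{OPT}>T_r$. So every arrival is handled after finitely many stages. Since also $T_0\le\mathrm{OPT}$, throughout stage $r$ we have
$$T_r\le(1+\delta)\,\mathrm{OPT}.$$

**Makespan.** By Lemma 3(b), the active jobs put on each machine a load of at most
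$$(1+\delta)T_r+\min\{T_r,p_{\max}\}\le\big((1+\delta)^2+\delta\big)\mathrm{OPT}+\min\{\mathrm{OPT},p_{\max}\}.$$

The jobs born in stage $s$ were all active in the last output of that stage. At their homes, they therefore contribute at most $(2+\delta)T_s$ to each machine. By the choice of $K$, the retired load on a machine is at most
$$\sum_{s\le r-K}(2+\delta)T_s\le(2+\delta)\frac{(1+\delta)^{1-K}}{\delta}\,T_r\le(2+\delta)\delta\,T_r\le3\delta\,\mathrm{OPT}.$$
Since $(1+\delta)^2+4\delta\le1+\varepsilon$, the makespan bound follows.

**Recourse.** Fix any time. For a stage $r$ that has produced an output, let $W_r$ be the total moving cost of the active jobs in its latest output. For other stages let $W_r=0$. A job born in stage $s$ contributes to $W_r$ only if $s\le r<s+K$. Hence $\sum_rW_r\le K\sum_jw_j$.

There are three kinds of payment.

- Each retired job moves to its home at most once.
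- At the first output of stage $r$, moving the active jobs costs at most $W_r$.
- Between two outputs of stage $r$, only evicted jobs move. By Lemma 3(c), these moves cost at most $4W_r/\delta$ in total.

The amortized recourse is therefore at most $1+K(1+4/\delta)=O(\varepsilon^{-2}\log(2/\varepsilon))$.

**Running time.** With unit costs, each stage makes at most $n+4n/\delta$ placements. There are at most $2+\log_{1+\delta}(\mathrm{OPT}/T_0)$ stages. Each pressure and yield point is a sum of $O(n/\delta)$ reciprocals of input sizes, so all numbers have polynomial length. This proves Theorem 1. ∎

## 3. A network with long shortest paths

The notation from here on is independent of Section 2.

A *network* is a directed multigraph with positive integer arc lengths and a sink $t$. Its *size* is its total arc length. The arcs that initially enter $t$ are its *exits*. A *request* at a vertex $v$ is served by choosing a shortest directed path from $v$ to $t$ and reversing all its arcs.

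**Proposition 4.** *Let $k\ge4$ be even and let $N=k^{6k-3}$. There are an acyclic network of size at most $5N$ and a sequence of requests such that:*

- *every request has a unique shortest path;*
- *every exit is used exactly once;*
- *the paths have total length at least $k^2N$.*

### 3.1 Construction

Put $B=k^3$ and $m=B^{k-1}$, so that $N=mB^k$. The vertices other than $t$ form a grid with rows $0,\dots,m-1$. In every row, consecutive columns are joined by a *horizontal* arc of length $1$, initially pointing right.

For $0\le j\le k-1$, a *$j$-block* is a set of rows of the form $\{qB^j,\dots,(q+1)B^j-1\}$ with $q$ an integer. A $0$-block is a single row, and the only $(k-1)$-block is the set of all rows.

We define $G_0,\dots,G_k$ recursively. $G_0$ is a single column. For $i\ge1$, $G_i$ consists of a new left column, then $B$ copies of $G_{i-1}$ side by side, then a new right column. The number $\ell_i$ of columns of $G_i$ satisfies $\ell_0=1$ and $\ell_i=B\ell_{i-1}+2$. Define $a_1=0$ and $a_{i+1}=a_i+k\ell_i$. Summing geometric series gives
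$$B^i\le\ell_i\le2B^i,\qquad a_i\le3kB^{i-1}.$$

For $i\ge 1$, *side $j$* of $G_i$ is its new left column if $j$ is odd, and its new right column if $j$ is even. Write $[x,j]$ for the vertex in row $x$ on side $j$.

For each row $x$ and each $1\le j\le k$, we give $G_i$ an arc leaving $[x,j]$, called its *pipe of level $j$* in row $x$.

- If $j\le k-1$ and $x+B^{j-1}$ lies in the same $j$-block as $x$, the pipe leads to $[x+B^{j-1},j]$ and has length $1$.
- Otherwise the pipe is an exit of length $1+(k-j)\ell_i+a_i$.

The network is $G_k$. A *gadget* is any copy of some $G_i$, $i\ge1$, in this recursion. The pipes *of* a gadget are those on its two new columns. The network is acyclic, because every arc goes right, or to a higher row in the same column, or to $t$.

**Size.** The horizontal arcs have total length at most $m\ell_k\le2N$.

A copy of $G_i$ has $km$ pipes. All $m$ pipes of level $k$ are exits, and $m/B$ pipes of each lower level are exits. Their total length is therefore
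$$km+ma_i+\frac mB\sum_{j=1}^{k-1}\big((k-j)\ell_i+a_i\big)\le km+2ma_i+\frac{mk^2\ell_i}{2B}\le(7k+k^2)\,mB^{i-1}.$$
This is at most $3k^2mB^{i-1}$. There are $B^{k-i}$ copies of $G_i$, and together they contribute at most $3k^2N/B=3N/k$. Summing over $i$ and adding the horizontal arcs gives size at most $5N$.

### 3.2 The requests

Fix a copy of $G_i$. For $0\le j\le k-1$, the *crossing* $(x,j)$ runs along row $x$ from side $j$ to side $j+1$, and then follows the pipe of level $j+1$ in row $x$.

The *chain* of $(x,j)$ consists of the crossings
$$(x,j),\quad(x+B^j,\,j+1),\quad(x+B^j+B^{j+1},\,j+2),\quad\dots$$
continued until a pipe is an exit. If that exit has level $r$, the chain has length
$$(r-j)\ell_i+(k-r)\ell_i+a_i=(k-j)\ell_i+a_i.\tag{1}$$

*Request $(x,j)$* means a request at the vertex $[x,j]$. For a $j$-block $X$, define $\mathrm{Sweep}(X)$ as follows.

- If $j=0$ and $X=\{x\}$, issue request $(x,0)$.
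- If $j\ge1$, let $X_1,\dots,X_B$ be the $(j-1)$-blocks of $X$ in increasing order. Issue request $(x,j)$ for every $x\in X_1$. Then run $\mathrm{Sweep}(X_1),\dots,\mathrm{Sweep}(X_B)$.

To *process* a copy of $G_i$, first process its copies of $G_{i-1}$ **from right to left**, and then run $\mathrm{Sweep}$ on the set of all rows. Processing $G_0$ does nothing. The request sequence of Proposition 4 is obtained by processing $G_k$.

We will show that each request is served by its chain. The next lemma concerns only the list of chains, taken in the order of their requests.

**Lemma 5.** *In the full sweep of a gadget, the following hold.*

*(a) Every crossing occurs in exactly one chain. The crossings of row $x$ occur in the order $(x,k-1),(x,k-2),\dots,(x,0)$.*

*(b) When the sweep of a $j$-block $X$ starts, every crossing $(y,j')$ with $y\le\max X$ and $j'>j$ has already occurred.*

*Proof.* Suppose $j\ge1$ and $x$ is not in the first $(j-1)$-block of its $j$-block. Then $(x,j)$ has the unique predecessor $(x-B^{j-1},j-1)$. All other crossings have no predecessor, and they are exactly the requested ones. So the requested chains partition the crossings.

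We claim that $(x,j)$ occurs during the sweep of the $j$-block of $x$ and, if $j\ge1$, before the sweep of the $(j-1)$-block of $x$ starts. This is immediate for a requested crossing. Any other crossing occurs in the same chain as its predecessor. By induction on $j$, this happens during the sweep of the preceding $(j-1)$-block, which lies in the same $j$-block. The claim follows, and it gives the order in (a).

For (b), the $(j'-1)$-block of $y$ either contains $X$ or lies entirely before $X$. In both cases its sweep starts no later than that of $X$. By the claim, $(y,j')$ has occurred by then. ∎

### 3.3 There are no shortcuts

**Lemma 6.** *The unique shortest path for each request is its chain.*

*Proof.* We use induction on time. Consider request $(x,j)$ in a copy $H$ of $G_i$, and assume that all earlier requests were served by their chains.

By Lemma 5(a), a completed full sweep of a gadget has used all pipes of that gadget. It has also reversed each of the gadget's rows $k$ times, and $k$ is even. The processing order therefore gives two facts.

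- Every horizontal arc not contained in $H$ points right.
- Every pipe of a gadget strictly inside $H$, or entirely to the right of $H$, is reversed. Such a pipe leads to a lower row in the same column, or leads out of $t$.

The chain of $(x,j)$ is currently a directed path. Indeed, by Lemma 5(a), its pipes are unused, and the crossings of each row alternate in direction. The first crossing of a row $y$ is $(y,k-1)$, which goes from left to right. By (1), the chain has length at most $k\ell_i+a_i=a_{i+1}$.

Let $P$ be any directed path from $[x,j]$ to $t$.

*Case 1: $P$ visits a column outside $H$.* It must leave $H$ to the right, and it cannot return. Every unused exit to the right of $H$ belongs to a gadget strictly containing $H$, and so has length greater than $a_{i+1}$. Thus $P$ is longer than the chain.

*Case 2: $P$ stays in the columns of $H$ until it reaches $t$.* All unreversed pipes on $P$, including its exit, are then pipes of $H$.

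For $j\le r\le k-1$, let $e_r$ be the last row of the $r$-block containing $x$. The sweeps of all these blocks have started. Crossing $(y,j')$ uses the pipe of level $j'+1$ in row $y$, so Lemma 5(b) gives:
$$\text{in rows }0,\dots,e_r,\text{ all pipes of }H\text{ of level at least }r+2\text{ are reversed.}\tag{2}$$

Define the *record* of a prefix of $P$ as the maximum of $j$ and the levels of the unreversed pipes it uses. We claim that a prefix with record $r$ that has not reached $t$ ends in a row at most $e_r$. We also claim that the record increases by at most one at each step.

Initially the record is $j$, and $x\le e_j$. Suppose the current record is $r$ and the current row is at most $e_r$. Horizontal arcs and reversed pipes increase neither the row nor the record. By (2), an unreversed pipe taken from this row has level $s\le r+1$. Unless it is an exit, it stays within an $s$-block, and hence within a $\max(r,s)$-block. It therefore ends in a row at most $e_{\max(r,s)}$. Both claims follow.

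Now let $r$ be the record of the whole path. Then $P$ uses unreversed pipes of levels $j+1,\dots,r$ in this order. These lie on alternating sides of $H$, starting with the side opposite $[x,j]$. So $P$ contains at least $(r-j)(\ell_i-1)$ horizontal arcs and at least $r-j$ pipes.

Count one unit for each of these arcs. The exit of $P$ has level at most $r$, so beyond its first unit it contributes at least $(k-r)\ell_i+a_i$. The length of $P$ is thus at least
$$(r-j)(\ell_i-1)+(r-j)+(k-r)\ell_i+a_i=(k-j)\ell_i+a_i.$$
By (1), this is the length of the chain. If equality holds, $P$ uses no pipes other than those $r-j$, and it runs straight along a row before each of them. Then $P$ is the chain. ∎

*Proof of Proposition 4.* Acyclicity and the size bound were shown in Section 3.1. Lemma 6 gives uniqueness, and Lemma 5(a) shows that every exit is used exactly once.

Each of the $B^{k-i}$ copies of $G_i$ receives $m$ requests of the form $(x,0)$. By (1), each of their paths has length at least $kB^i$. The total length is therefore at least
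$$\sum_{i=1}^kB^{k-i}\cdot m\cdot kB^i=k^2N.\qquad∎$$

## 4. Proof of Theorem 2

Take the network of Proposition 4, and replace every arc of length $\lambda$ by a directed path of $\lambda N^2$ unit arcs. The resulting network is acyclic. It has $E\le5N^3$ arcs, $q\le5N$ exits and $q$ requests. The shortest paths are still unique, and their total length is at least $k^2N^3$.

**Servers.** For each vertex $v\ne t$, create a set $S_v$ of servers whose size is the initial out-degree of $v$. Also create a *pool* $Z$ of $N^3$ servers. Assign a server $z_e\in Z$ to each exit $e$ by a uniformly random injection. This is the only randomness in the instance.

**Clients.** They arrive in three groups.

1. First come $N^3-q$ *pool clients*, each adjacent to all of $Z$.
2. Next comes one *arc client* for each arc $e=(u,v)$. It is adjacent to $S_u\cup S_v$, or to $S_u\cup\{z_e\}$ if $e$ is an exit. For every vertex, the arcs leaving it come before the arcs entering it. Such an order exists because the network is acyclic.
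3. Finally comes one *request client* for each request, in order. The client of a request at $v$ is adjacent to $S_v$.

There are $n=N^3+E$ clients and equally many servers. Fix any online tie-breaking rule.

**First group.** Each pool client takes a free server. The set of $q$ pool servers left free is independent of the random injection, which has not yet been revealed. By a union bound, all servers $z_e$ are occupied with probability at least
$$1-q^2/N^3\ge1-25/N.$$
Assume this event from now on.

**Second group.** We show by induction that the client of each arc $(u,v)$ is placed in $S_u$ without any reassignment. When it arrives, $S_u$ has a free server, since only clients of arcs leaving $u$ have been placed there. All its other neighbors are occupied: $S_v$ has been filled by the clients of the arcs leaving $v$, and each $z_e$ is occupied by assumption. So SAP must choose a free server of $S_u$. After this group, all servers outside $Z$ are occupied.

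**Third group.** Orient each arc away from the endpoint at which its client sits, regarding $Z$ as located at $t$. We maintain the following invariant, which holds after the second group.

- This orientation is the current orientation of the network under its request sequence.
- All free servers lie in $Z$, and their number equals the number of remaining requests.
- For every unused exit $e$, a pool client occupies $z_e$.

Consider an augmenting path from a new request client at $v$. A client displaced from a set $S_u$ either moves within $S_u$, or is an arc client moving in the direction of its arc. To reach a free server, the augmenting path must therefore trace a directed walk from $v$ to $t$ and then displace a pool client.

Conversely, every directed path of length $\lambda$ from $v$ to $t$ gives an augmenting path with exactly $\lambda+1$ reassignments. The new client takes the server of the first arc client, and each arc client takes the server of the next. The last one takes $z_e$, whose pool client moves to a free server.

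Hence every shortest augmenting path moves exactly the arc clients on the unique shortest path in the network, together with one pool client. It reverses that path and preserves the invariant.

It follows that SAP makes at least $k^2N^3\ge k^2n/6$ reassignments. It also matches every client, so the instance has a perfect matching. All instances in the distribution are isomorphic by a permutation of $Z$, so all of them have one.

Finally, $N^3\le n\le6N^3$ and $N=k^{6k-3}$ give $\log n=\Theta(k\log k)$. Hence $k=\Theta(\log n/\log\log n)$, which proves Theorem 2. ∎

## 5. Remaining questions

Theorem 2 concerns SAP. It does not decide whether some other online algorithm maintains a maximum matching with $O(n\log n)$ reassignments. For SAP itself, a gap of $(\log\log n)^2$ remains. Theorem 1 does not decide whether ratio exactly $2$ is achievable with constant recourse.
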